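\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2.5cm,bottom=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ind}{ind}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title{Infinite order of Dehn twists and of symplectic monodromy\\ on minimal manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Dehn twist on a closed symplectic manifold of any dimension $2n\geq 4$ has infinite order modulo Hamiltonian isotopy, unless some sphere in the manifold has both positive area and positive Chern number. No semipositivity is assumed. The method also applies to degenerations of projective manifolds with nef canonical class. If the symplectic monodromy has finite order, the central fibre is irreducible and log terminal, and it is smooth whenever the total space is. We show that the hypothesis on the total space cannot be dropped in complex dimension five or more.
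\end{abstract}

\section{Introduction}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq 4$, and let $\tau$ be a composition of Dehn twists about disjoint framed Lagrangian spheres. Pedrotti \cite{Ped22} studies the fixed point Floer cohomology of $\tau$ when $M$ is $w^+$-monotone, with a view to counting sections of Lefschetz fibrations. The problem that has motivated such computations since Seidel's thesis \cite{Sei97} is to find the order of $\tau$ as a symplectic mapping class.

Smooth topology does not decide this, since for even $n$ a twist has finite order up to smooth isotopy \cite{KRW23}. Seidel proved that the square of a twist is nontrivial on a large class of four-manifolds \cite{Sei97,Sei08}, and used gradings to obtain infinite order in Calabi--Yau examples \cite{Sei00}. Tonkonog \cite{Ton15} obtained infinite order for vanishing spheres of $w^+$-monotone hypersurfaces in Grassmannians, and of certain other divisors with an involution. For a recent instance of the question in dimension four, see \cite[Question 1.3]{Du26}.

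A Dehn twist is the monodromy of the simplest degeneration, so the problem is part of a larger one: does monodromy detect that a family of projective manifolds acquires a singular fibre? For curves the mapping class does. In higher dimension the action on cohomology does not \cite{Fri83,Mor83,Voi90}. Other obstructions to filling in a smooth fibre come from motivic zeta functions \cite{LN24}, analytic torsion \cite{EF26} and Seiberg--Witten theory \cite{YZ26}.

We address both problems in all dimensions. Throughout, a symplectomorphism has \emph{finite order} if some positive power of it is Hamiltonian.

\begin{theorem}\label{thm:twist}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq4$, and let $V_1,\dots,V_b$, $b\geq 1$, be pairwise disjoint framed Lagrangian spheres. If $\tau_{V_1}\cdots\tau_{V_b}$ has finite order, then there is $A\in\pi_2(M)$ with $\omega(A)>0$ and $c_1(A)>0$.
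\end{theorem}

In particular, every Lagrangian sphere in every canonically polarised manifold has a twist of infinite order. Some hypothesis is needed, because the twist on a quadric has order at most two (see \cite[\S1.2]{Ton15}).

For the second result, let $f:\X\to\Delta$ be the restriction to a small disc of a flat projective family over a curve. We assume that $\X$ is normal, that the fibres $X_t$ are connected of dimension $n\geq2$, and that $f$ is smooth over $\Delta\setminus0$. We call $f$ a \emph{minimal degeneration} if $(\X,X_0)$ is log canonical and $K_\X$ is $f$-nef. Examples are semistable families with nef canonical class, and the stable models that every family of canonically polarised manifolds acquires after base change \cite{Kol23}. An $f$-ample line bundle $L$ provides a K\"ahler form, and parallel transport around $0$ gives the symplectic monodromy $\varphi$. If $X_0$ is smooth, then $\varphi$ is Hamiltonian.

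\begin{theorem}\label{thm:deg}
Let $f:\X\to\Delta$ be a minimal degeneration of any relative dimension $n\geq 2$, with any $f$-ample $L$. Suppose that $\varphi$ has finite order.
\begin{enumerate}
\item[(a)] The fibre $X_0$ is irreducible and normal, with klt singularities.
\item[(b)] If $\X$ is smooth, then $X_0$ is smooth.
\item[(c)] If $K_\X\sim_\Q\kappa L$ for some $\kappa\geq0$, then $X_0$ has no isolated complete intersection singular point.
\end{enumerate}
\end{theorem}

Thus symplectic monodromy detects exactly whether $X_0$ is singular when the total space is smooth. It does the same for canonically polarised and Calabi--Yau families whose limit has only isolated complete intersection singularities. It cannot do so in general.

\begin{theorem}\label{thm:example}
For every $n\geq5$ there is a minimal degeneration of relative dimension $n$, with $K_\X$ ample and $L=K_\X$, such that $\varphi$ is Hamiltonian and $X_0$ is singular.
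\end{theorem}

\begin{rem}\label{rem:pi0}
If $H^1(M;\R)=0$, our notion of order is the order in $\pi_0\mathrm{Symp}(M,\omega)$. Theorems \ref{thm:twist} and \ref{thm:deg} also hold for the order in $\pi_0\mathrm{Symp}$ when $[\omega]$ is a positive multiple of $-c_1(M)$, respectively when $L$ is a positive multiple of $K_\X$; see Section \ref{sec:deg}. We prove nothing about products of twists of mixed signs, or about Fano manifolds.
\end{rem}

Applying Theorem \ref{thm:deg}(b) near a nodal member of a Lefschetz pencil gives the following.

\begin{cor}
Let $Z$ be a projective manifold of dimension at least three, and let $L$ be very ample with $K_Z+L$ nef. The Dehn twist about a vanishing sphere in a smooth member of $|L|$ has infinite order.
\end{cor}

For Grassmannians this covers the degrees left out of \cite[Theorem 1.2]{Ton15}, so that theorem now holds in every degree $d\geq3$, as Tonkonog expected.

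The proof runs as follows. If $\varphi^k$ is Hamiltonian, then $k$ copies of the singular fibre fit into a closed symplectic manifold $W\to S^2$. We evaluate in two ways the number of holomorphic sections of $W$ through a point. Stretching the neck around one singular fibre shows that this number is zero. On the other hand, if it were zero, then all section counts in a fibre sum with $n+1$ copies of $W$ would vanish for reasons of degree. We exhibit such a fibre sum, with one cylindrical end, which contains exactly one section of least area.

Both halves rest on a description of the periodic orbits of the monodromy, which we obtain from a metric of Poincar\'e type. They also use an estimate showing that, below any given energy, Floer curves inherit the nefness of the canonical class. We never define Floer cohomology. This is why semipositivity is not needed.

Several of these ideas have precedents. Counts of sections and their behaviour under fibre sum come from the work of Seidel, Lalonde--McDuff--Polterovich \cite{LMP99} and McDuff \cite{McD00}. Their use against a nilpotent ideal of quantum cohomology follows \cite{McD09}. The relation between Conley--Zehnder indices of the monodromy and discrepancies is due to McLean \cite{McL19}; see also \cite{FP24,BH26}. Choosing the length of the neck after an energy bound is the strategy of \cite{Ped22}, although we use no result of that paper. The conclusion of Theorem \ref{thm:twist} has the same form as that of Ginzburg and G\"urel \cite{GG19} for the Conley conjecture.

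\tableofcontents

\section{Setting up the counts of sections}
\subsection{Degenerations}\label{sec:deg}
The following notion covers both Lefschetz fibrations and algebraic families.

\begin{defi}
A \emph{degeneration} consists of a compact symplectic manifold with boundary $(\X,\Omega)$ of dimension $2n+2$, a compatible almost complex structure $J$, and a $J$-holomorphic map $f$ onto a closed disc $\Delta$. We require that the fibres are closed and connected, that $0$ is the only possible critical value, and that $J$ is integrable near the critical locus.

The degeneration has \emph{normal crossings} if $X_0=\sum m_iE_i$ with each $E_i$ smooth and connected, and $f=\prod x_i^{m_i}$ in holomorphic coordinates near each critical point.
\end{defi}

We shrink $\Delta$ freely and denote a smooth fibre by $(M,\omega)$. By Hironaka's theorem, blow-ups with centres over the critical locus turn any degeneration into one with normal crossings. The blow-up carries a compatible symplectic form which over $\Delta\setminus0$ is cohomologous to the old one. Since $f$ vanishes to order at least two at a critical point of $X_0$, every new component has multiplicity at least two.

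Finite order will enter only through the following condition.
\begin{itemize}
\item[$(H_k)$] The pull-back of $\X|_{\partial\Delta}$ under the $k$-fold cover of the circle has a trivialisation, as a bundle of symplectic manifolds, in which $[\Omega]$ is pulled back from $M$.
\end{itemize}
This holds if $\varphi^k$ is Hamiltonian. It also holds if $\varphi^k$ is symplectically isotopic to the identity and $[\Omega]$ is a multiple of $c_1(\X)$, because the vertical tangent bundle is pulled back from $M$ in any symplectic trivialisation. This accounts for Remark \ref{rem:pi0}. By Moser's argument, $(H_k)$ is unaffected by shrinking $\Delta$, or by deforming $\Omega$ through cohomologous fibrewise symplectic forms.

In the normal crossings case, the bundle $\ker df$ extends over $\X$ as the kernel $\T$ of $d\log f$ on the logarithmic tangent bundle. It satisfies $-c_1(\T)=-c_1(\X)+\sum[E_i]$.

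\begin{defi}
A class $P\in H^2(\X;\Q)$ is \emph{nef} if it is a limit of real classes, each of which agrees on $\pi_2(\X)$ with the class of a closed two-form $\Theta$ satisfying $\Theta(v,Jv)\geq0$ for all $v$. A normal crossings degeneration is \emph{nef} if we are given a decomposition
\begin{equation}\label{eq:discrepancy}
-c_1(\T)=P+\sum a_i[E_i]
\end{equation}
with $P$ nef. A component $E_i$ is \emph{essential} if $m_i=1$ and $a_i=0$.
\end{defi}

Note that $P|_M=-c_1(M)$, so every $J$-holomorphic sphere in $M$ has $c_1\leq0$.

\begin{rem}\label{rem:resolve}
Suppose that $\X$ is obtained as above from a degeneration $\X'$ with $-c_1(\X')$ nef. Then \eqref{eq:discrepancy} holds with $P$ the pull-back of $-c_1(\X')$ and $a_i$ the log discrepancy of $E_i$ with respect to $(\X',X'_0)$. The components of multiplicity one are not exceptional, so all of them are essential.
\end{rem}

\subsection{Sections and their virtual counts}
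By a \emph{fibration} we mean a proper map to an oriented surface, together with a closed two-form $\Omega$ on the total space which is symplectic on the smooth fibres. We allow finitely many singular fibres. Near each of them, the map must become a degeneration after a form from the base is added to $\Omega$. We always take $\Omega$ nonnegative on complex lines near the critical points.

The $\Omega$-orthogonal complement of the fibres is a connection, and we call the restriction of $\Omega$ to it the \emph{curvature}. Complex structures on the base and on the fibres determine one on the total space. The area $\int u^*\Omega$ of a holomorphic section $u$ is its vertical energy plus the integral of the curvature along $u$. Hence the area is at least $-\nu$, where $\nu$ is the integral over the base of the fibrewise maximum of the negative part of the curvature. We call $\nu$ the \emph{negative curvature} of the fibration. Adding a large form from the base makes $\Omega$ a taming symplectic form.

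A \emph{stable section} is a genus zero stable map of degree one over the base. It consists of a section, its \emph{main component}, together with trees of spheres in fibres. We identify two classes of stable sections if they have the same area, the same Chern number, and the same intersection numbers with the components of the singular fibres.

Let $W\to S^2$ be a fibration and $\iota:M\to W$ the inclusion of a smooth fibre. For a section class $\sigma$, one-point Gromov--Witten invariants define a class $S_\sigma\in H^{\mathrm{even}}(M;\Q)$ by
\[
\int_M S_\sigma\cup\beta=\langle\iota_!\beta\rangle_\sigma\qquad\text{for all }\beta\in H^*(M;\Q).
\]
The component of $S_\sigma$ in degree zero is the number $\langle\pt\rangle_\sigma$ of sections through a point. We write $n_\sigma$ for the virtual number of stable sections in class $\sigma$, with $n_\sigma=0$ if the virtual dimension is not zero.

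We use the following standard properties of the virtual fundamental class \cite{FO99,LT98,Par16}.
\begin{itemize}
\item[(V1)] A compact moduli space of stable maps carries a rational virtual class. It vanishes if the space is empty, and is the usual fundamental class if all the curves are regular and have no automorphisms.
\item[(V2)] The resulting invariants are constant along a path of data whose total moduli space is compact.
\item[(V3)] Suppose that the fibration is the product $(M\times\Sigma,\omega)$ over a sphere $\Sigma$ with $h+1$ holes. Cut along $\partial\Sigma$ and cap with copies of $M\times D^2$, obtaining $M\times S^2$ and fibrations $W_0,\dots,W_h$. Then
\begin{equation}\label{eq:split}
n_\sigma=\sum\int_{[\mathcal M_A]^{\mathrm{vir}}}\ \prod_{j=0}^h\mathrm{ev}_j^*S_{\sigma_j}(W_j).
\end{equation}
The sum is over all $(A,\sigma_0,\dots,\sigma_h)$ which glue to $\sigma$. Here $\mathcal M_A$ is the space of stable sections of $M\times S^2$ in class $A+[S^2]$, with one marked point over each of $h+1$ fixed points of $S^2$. Its virtual dimension is $2n+2c_1(A)$.
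\end{itemize}
Property (V3) is the composition rule of \cite{LMP99,McD00}, and is a case of the symplectic sum formula \cite{LR01,IP04}. Singular fibres play no role in it, since the total spaces are smooth and the gluing takes place along smooth fibres.

The references treat closed targets. Their constructions take place near the curves being counted, and closedness serves to make the moduli spaces compact. We apply them once to an open target, in Proposition \ref{prop:nonvanishing}, where we prove compactness directly. All our non-existence statements concern main components or simple spheres, for which classical transversality \cite{FHS95,MS12} suffices.

\subsection{Stretching the neck with a Poincar\'e metric}
Let $\X$ have normal crossings, and let $\mathcal N$ be a small neighbourhood of the critical locus on which $J$ is integrable. We write $d^cg=-dg\circ J$ and $\theta=\arg f$.

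For each $i$ we patch local functions with a partition of unity, the same for all $i$. In a holomorphic chart we use $-\log|x_i|^2$, or $0$ if $E_i$ misses the chart. Away from the critical locus we use $-\log|f|^2$ near $E_i$ and $0$ near the other components. After adding a large constant we obtain functions $\rho_i$, as large as we like, with the following properties:
\begin{itemize}
\item $\rho_i+\log|x_i|^2$ is smooth near $E_i$, and $\rho_i$ is smooth elsewhere;
\item $\rho:=\sum m_i\rho_i=\mathrm{const}-\log|f|^2$;
\item outside a compact subset of $\mathcal N$, each $\rho_i$ is locally a function of $f$.
\end{itemize}
On $\X\setminus X_0$ put
\[
\Omega_\infty=\Omega-\sum dd^c\log\rho_i=\Omega-\sum\frac{dd^c\rho_i}{\rho_i}+\sum\frac{d\rho_i\wedge d^c\rho_i}{\rho_i^2}.
\]
The forms $dd^c\rho_i$ extend smoothly over $X_0$. So if the constant is large, $\Omega_\infty$ is compatible with $J$ and $\Omega_\infty\geq\Omega/2$.

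For $R\gg0$, choose a convex function $h_R(s)$ which equals $-\log s$ for $s\leq2R$, is constant for large $s$, and satisfies $|h_R'(s)|\leq1/s$. Then
\[
\Omega_R=\Omega+\sum dd^ch_R(\rho_i)
\]
is a compatible symplectic form on all of $\X$. It is cohomologous to $\Omega$, satisfies $\Omega_R\geq\Omega/2$, and equals $\Omega_\infty$ on $\{\rho\leq2R\}$.

Let $Y=\{\rho=R\}$, and let $\xi$ be the $\Omega_\infty$-horizontal lift of $\partial_\theta$. A \emph{$d$-orbit} is a closed orbit of $\xi$ in $Y$ which covers the base circle $d$ times. A short loop $\gamma$ in $\X$ bounds a small disc $D_\gamma$, unique up to homotopy.

\begin{lemma}\label{lem:orbits}
Fix $d\geq1$. The following hold for large $R$.
\begin{enumerate}
\item On $Y$ we have $|\xi|=O(1/R)$ in the metric of $\Omega_\infty$, hence also in that of $\Omega$. The curvature of $\Omega_\infty$ is $O(\rho^{-2})\,|d\rho\wedge d\theta|$.
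\item Along a $d$-orbit $\gamma$, the linearised flow stays $O(1/R)$-close to the identity in a unitary frame of $\T$ which extends, as a complex frame, over $D_\gamma$.
\item The numbers $k_i(\gamma)=D_\gamma\cdot E_i$ are nonnegative and satisfy $\sum m_ik_i=d$. If $k_i(\gamma)=0$, then $\rho_i$ is bounded along $\gamma$ by a constant independent of $R$ and $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside a compact subset of $\mathcal N$, the map $f$ is a submersion and $\Omega_\infty-\Omega$ is pulled back from the base. There $\xi$ is the lift of $\partial_\theta$ for a connection that is smooth across $X_0$, and all the claims are clear. So we work in finitely many holomorphic charts $(x_i,y_a)$, $i\in I$, in which $f=\prod x_i^{m_i}$ and $|x_i|<1/2$.

Near a point $p\in Y$ we use the quasi-coordinates of \cite{Kob84}. They are $(\zeta_i,y_a)$, where
\[
x_i=x_i(p)e^{\ell_i\zeta_i},\qquad \ell_i=-\log|x_i(p)|,\qquad|\zeta_i|<1/2 .
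\]
Then $\rho_i=2\ell_i(1-\operatorname{Re}\zeta_i)$ plus a smooth function of $(x,y)$, and each $\zeta$-derivative of $x_i$ is bounded uniformly in $p$. Hence in these coordinates $\Omega_\infty$ is uniformly equivalent to the Euclidean form, with uniformly bounded derivatives.

The function $F=\log f=\mathrm{const}+\sum m_i\ell_i\zeta_i$ is affine, and $\sum m_i\ell_i=R/2+O(1)$. The $(1,0)$-part of $\xi$ is $\sqrt{-1}\,(dF)^\sharp/|dF|^2$. Therefore $\xi$ and its first derivatives are $O(1/R)$. This proves (1), since the curvature is a constant multiple of $|\xi|^2\,d\rho\wedge d\theta$.

The vector fields $\partial_{\zeta_i}=\ell_ix_i\partial_{x_i}$ and $\partial_{y_a}$ form a single-valued frame of the logarithmic tangent bundle over the whole chart. In this frame $\T=\ker dF$ is a constant subspace. Along a $d$-orbit, the linearised flow differs from the identity by $O(1/R)$, and the coefficients of the metric vary by $O(1/R)$. Applying Gram--Schmidt to a constant basis of $\T$ gives (2).

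For (3), normalise the Hermitian form of $\Omega_\infty$ as $h_0+2\sum\rho_l^{-2}\partial\rho_l\otimes\bar\partial\rho_l$, where $h_0$ has bounded coefficients in $(x,y)$. Put $e_i=x_i\partial_{x_i}$. Since $\partial\rho_l(e_i)=-\delta_{il}+O(|x_i|)$, the covector dual to $e_i$ is $-2\rho_i^{-2}\bar\partial\rho_i$, up to an error of norm $O(|x_i|)$. So for every $(1,0)$-form $\beta$,
\[
\langle\beta,\partial\rho_i\rangle=-\tfrac12\rho_i^2\,\beta(e_i)+O(\rho_i^2|x_i|\,|\beta|).
\]
Apply this to smooth forms $\beta$, and to $\beta=\partial\rho_l$ with $\rho_l\leq\rho_i$. Since $\rho_i^3|x_i|$ is bounded and $d\log x_i+\partial\rho_i$ is smooth, we obtain
\[
\langle d\log x_i,d\log x_l\rangle=\tfrac12\delta_{il}\rho_i^2+O(1).
\]
Along an orbit, therefore,
\[
\frac{d}{d\theta}\arg x_i=\frac{m_i\rho_i^2+O(1)}{\sum_{l\in I} m_l^2\rho_l^2+O(1)}.
\]
The right side is at least $-O(R^{-2})$, so the winding number $k_i$ of $x_i$ is nonnegative. The right side is positive wherever $\rho_i$ exceeds a fixed constant, and $\rho_i$ changes only by a factor $1+O(1/R)$ along the orbit. This gives the last claim. Finally, $\sum m_ik_i$ is the winding number of $f$.
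\end{proof}

Adding $d(G\,d\theta)$ to the form on $Y$, or on a finite cover of $Y$, changes $\xi$ by the Hamiltonian vector field $X_G$, where $\iota_{X_G}\omega=dG$. For a nondegenerate orbit $\gamma$ we put $\deg\gamma=n+\mu_{CZ}(\gamma)$, computed in the trivialisation of $\T$ over $D_\gamma$. The convention is that a critical point of a small autonomous Hamiltonian has degree equal to its Morse index. By Lemma \ref{lem:orbits}(2), the orbits of any sufficiently small nondegenerate perturbation satisfy
\begin{equation}\label{eq:degree}
0\leq\deg\gamma\leq2n .
\end{equation}

We orient cylindrical ends so that the coordinate $s$ increases away from the singular fibre. Let $u$ be a section of $\{\rho\geq R\}\cup([0,\infty)\times Y)$ asymptotic to $\gamma$. Let $v$ be a Floer cylinder with limits $\gamma_\pm$ as $s\to\pm\infty$. Project these curves to $\X$ and cap their ends with the small discs, obtaining spherical classes $[u]$ and $[v]$. The Riemann--Roch formula gives
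\begin{equation}\label{eq:index}
\ind u=\deg\gamma+2c_1(\T)\cdot[u],\qquad
\ind v=\deg\gamma_+-\deg\gamma_-+2c_1(\T)\cdot[v].
\end{equation}

For the first iterate of the monodromy we can improve \eqref{eq:degree}.

\begin{lemma}\label{lem:first}
Suppose that $X_0$ is singular. For large $R$ there is a function $G$ on $Y$, supported at a fixed distance from the critical locus and of size $O(R^{-2})$ together with its derivatives, such that all $1$-orbits of $\Omega_\infty|_Y+d(G\,d\theta)$ are nondegenerate and have degree at most $2n-1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:orbits}(3), a $1$-orbit of $\xi$ has $k_j=1$ for a single $j$ with $m_j=1$, and all other $k_i$ vanish. So $H_j=\sum_{i\neq j}m_i\rho_i$ is bounded along it. The orbit therefore lies near a fixed compact subset of $E_j^\circ=E_j\setminus\bigcup_{i\neq j}E_i$.

Since $X_0$ is connected and singular, $E_j^\circ$ is connected and noncompact. The function $H_j$ is proper on $E_j^\circ$. It has no critical points outside a compact set, because $x_i\partial_{x_i}H_j\to-m_i$ as $x_i\to0$. By cancellation of top-dimensional handles \cite[Theorem 8.1]{Mil65}, there is a compactly supported $G_j$ such that $H_j+G_j$ is Morse and has no critical point of index $2n$.

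For each $j$ with $m_j=1$, trivialise $f$ smoothly near a large compact subset of $E_j^\circ$, and put $G=2R^{-2}G_j$ there. All perturbed $1$-orbits stay over these compact sets. On $Y$ we have $\rho_j=R-H_j$, and $d^c\rho=-2\,d\theta$. Hence
\[
-dd^c\log\rho_j\big|_Y=d\left(\frac{2\,d\theta+d^cH_j}{R-H_j}\right).
\]
Up to an error $O(e^{-R/2})$, the perturbed form is thus
\[
\omega_R+d\left(\frac{2}{R-H_j}+\frac{2G_j}{R^2}\right)\wedge d\theta ,
\]
where $\omega_R$ is a form on the compact set which converges to a symplectic form as $R\to\infty$. So the return map is $\mathrm{id}+4\pi R^{-2}(X_{H_j+G_j}+O(1/R))$ in the $C^1$ sense. For large $R$ its fixed points are nondegenerate and correspond to the critical points of $H_j+G_j$. Their degrees are the Morse indices.
\end{proof}

\section{Lower bounds on the canonical degree of certain pseudoholomorphic curves}
The curves in \eqref{eq:index} are not $J$-holomorphic as maps to $\X$, but by Lemma \ref{lem:orbits}(1) they nearly are. We show that this suffices for a nef class to be nonnegative on them. Norms in this section refer to the metric of $\Omega$.

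\begin{prop}\label{prop:nef}
Let $P$ be nef and let $\Upsilon>0$. There is $\delta>0$ with the following property. Let $v$ be a smooth map to $\X$ whose domain is a sphere, a cylinder $\R\times S^1$, or a disc with $[0,\infty)\times S^1$ attached. Suppose that $v$ converges at each end to a loop of length less than $\delta$, and that
\begin{align*}
|dv\circ j-J\circ dv|&\leq\delta|dv|, & \textstyle\int|dv|^2&\leq\Upsilon&&\text{on the sphere or disc},\\
|\partial_\theta v-J\partial_sv|&\leq\delta(1+|\partial_sv|), & \textstyle\int|\partial_sv|^2&\leq\Upsilon&&\text{on the cylindrical part}.
\end{align*}
Then $P\cdot[v]\geq0$.
\end{prop}

\begin{proof}
We cut $v$ into spheres of bounded size and use integrality on each. The constants are chosen in the following order.
\begin{itemize}
\item Choose $q\geq1$ with $qP$ integral.
\item Choose a closed form $\Theta$, nonnegative on complex lines, such that $|P\cdot C-\int_C\Theta|<1/(2q)$ for every sphere $C$ of Riemannian area at most $3\Upsilon+3$. This is possible because $P$ is nef.
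\item Choose $\eta>0$ such that any loop of length at most $3\sqrt{2\pi\eta}$ bounds a small disc of area at most $1$ on which $|\int\Theta|<1/(8q)$.
\end{itemize}
The number $\delta$ will be small in terms of these.

Call $s$ \emph{good} if $\int|\partial_sv(s,\theta)|^2d\theta\leq\eta$. Since $|\partial_\theta v|\leq2|\partial_sv|+\delta$, the loop $v(s,\cdot)$ then has length at most $3\sqrt{2\pi\eta}$. Every interval of length $1+\Upsilon/\eta$ contains a good value. So we can cut the domain at good values into pieces whose cylindrical parts have length at most $\ell=2+2\Upsilon/\eta$. Cap each piece with small discs. The resulting spheres $C$ are null-homotopic far out on the ends, and their classes add up to $[v]$.

By the Cauchy--Schwarz inequality, the cylindrical part of a piece has area at most $2\Upsilon+\delta\sqrt{2\pi\ell\Upsilon}$. So each $C$ has area at most $3\Upsilon+3$ when $\delta$ is small. On the cylindrical part,
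\[
\Theta(\partial_sv,\partial_\theta v)\geq\Theta(\partial_sv,\partial_\theta v-J\partial_sv)\geq-\delta\|\Theta\|\,(|\partial_sv|+|\partial_sv|^2).
\]
On the disc or sphere, similarly, $v^*\Theta\geq-\delta\|\Theta\|\,|dv|^2$. The integral of $\Theta$ over a piece is therefore at least $-\delta\|\Theta\|(2\Upsilon+\sqrt{2\pi\ell\Upsilon})$, which exceeds $-1/(4q)$ when $\delta$ is small.

Including the caps, $\int_C\Theta>-1/(2q)$, and so $P\cdot C>-1/q$. Since $qP$ is integral, $P\cdot C\geq0$. Summing over the pieces proves the claim.
\end{proof}

\begin{rem}\label{rem:apply}
Fix an energy bound and the degree of a cover of $Y$. Take $R$ large, and take complex structures on the fibres that are sufficiently $C^0$-close to $J$. Proposition \ref{prop:nef} then applies to the projections of all the curves in \eqref{eq:index} whose energy is below the bound. Indeed, the horizontal terms in their equation are $O(1/R)$, and $\Omega_R\geq\Omega/2$ bounds the required integrals independently of $R$. It also applies to spheres in smooth fibres. So those with area below the bound have $c_1\leq0$.
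\end{rem}

\section{Counting sections through a point}
\subsection{A vanishing result}

\begin{prop}\label{prop:vanishing}
Let $W\to S^2$ be a fibration. Suppose that near one singular fibre it is, up to deformation, a nef normal crossings degeneration in which every component of multiplicity one is essential. Then $\langle\pt\rangle_\sigma=0$ for every section class $\sigma$.
\end{prop}

\begin{proof}
Suppose that $\langle\pt\rangle_\sigma\neq0$. Near the singular fibre, deform $\Omega$ to $\Omega_R$. We cut off the primitive of $\Omega_R-\Omega$ by a function on the base, over an annulus that does not depend on $R$. Insert a neck $[0,T]\times Y$, and on its interior turn on the perturbation of Lemma \ref{lem:first}. The class of the form is unchanged, and the negative curvature is bounded independently of $R$ and $T$. Hence stable sections in class $\sigma$ obey an energy bound independent of $R$ and $T$. Fix $R$ so large that Remark \ref{rem:apply} applies with this bound.

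Choose a smooth fibre $X_{t_0}$ in $\{\rho>R\}$. Perturb $J$ slightly, keeping the projection holomorphic, so that two conditions hold. All simple spheres in $X_{t_0}$ are regular, and so are all finite energy sections of $\{\rho\geq R\}\cup([0,\infty)\times Y)$. The second condition can be achieved by a perturbation over a small disc of regular values.

Simple spheres in $X_{t_0}$ below the energy bound have $c_1\leq0$, so they sweep out a set of dimension at most $2n-4$. Choose $y_0\in X_{t_0}$ outside this set. We also take $y_0$ to be a regular value of evaluation at $t_0$ on each of the countably many spaces of sections.

For every $T$ there is a stable section in class $\sigma$ through $y_0$. Let $T\to\infty$. By Gromov--Floer compactness, we obtain a stable section of the inner piece which passes through $y_0$ and is asymptotic to a $1$-orbit $\gamma$. No bubble passes through $y_0$, so the main component $u$ does. By the choice of $y_0$, $\ind u\geq2n$.

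Both $u$ and $D_\gamma$ have zero intersection number with each component of multiplicity greater than one. The other components have $a_i=0$. So \eqref{eq:discrepancy}, \eqref{eq:index}, Lemma \ref{lem:first} and Proposition \ref{prop:nef} give
\[
\ind u=\deg\gamma-2P\cdot[u]\leq2n-1 ,
\]
a contradiction.
\end{proof}

\subsection{A non-vanishing result}
Let $\Lambda$ be the Novikov field of series $\sum c_jT^{\epsilon_j}$ with $c_j\in\Q$ and $\epsilon_j\to+\infty$.

Suppose that $\X$ satisfies $(H_k)$. Pull it back by a $k$-fold cover of $\Delta$ branched at a regular value, and glue in $M\times D^2$ using $(H_k)$. This gives a fibration $W\to S^2$ with $k$ copies of $X_0$ as singular fibres. For an essential component $E_l$, a section class has \emph{type $l$} if, in each of these fibres, it has intersection number $1$ with $E_l$ and $0$ with the other components. Put
\[
S_l=\sum_{\sigma\text{ of type }l}S_\sigma\,T^{\Omega(\sigma)}\in H^{\mathrm{even}}(M;\Lambda),
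\]
and let $\lambda_l\in\Lambda$ be its component in degree zero. Another extension of $[\Omega]$ over $M\times D^2$ multiplies all the $S_l$ by the same power of $T$.

\begin{prop}\label{prop:nonvanishing}
Let $\X$ be a nef normal crossings degeneration with all $a_i\geq0$, satisfying $(H_k)$. Let $E_1,\dots,E_e$ be distinct essential components. Then $\sum\mu_l\lambda_l\neq0$ for every nonzero $\mu\in\Lambda^e$. In particular there is at most one essential component, and if there is one then $\langle\pt\rangle_\sigma\neq0$ for some section class $\sigma$ of $W$.
\end{prop}

\begin{proof}
Put $N=k(n+1)$. We count sections of a fibration over $\C$ with $N$ singular fibres, before and after a deformation.

\medskip\noindent\emph{Step 1: horizontal sections.}
For each $l$, choose a small Darboux ball $B\subset E_l$ outside $\mathcal N$, with a coordinate $z$ in which $J$ is standard at the centre. Radial parallel transport identifies a neighbourhood of $B$ with $B\times\Delta$. Writing $t=re^{\sqrt{-1}\theta}$, we have there
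\[
\Omega_R=\omega_B+d(A\,d\theta).
\]
The function $A$ vanishes at $r=0$, and the curvature is $\partial_rA\,dr\wedge d\theta$, with $\partial_rA>0$ for $r>0$. Moreover $A$ and its $z$-derivatives are $O(1/\rho)$, and $A$ does not depend on $R$ where $\rho\leq2R$.

Let $\chi(z)$ be a cut-off function on $B$ equal to $1$ near $0$, and replace $A$ by
\[
\chi|z|^2r^2+(1-\chi)A .
\]
This changes neither the class of $\Omega_R$ nor its restriction to the fibres. The curvature is still nonnegative, and over $r>0$ it vanishes exactly along the sections $u_l=\{z=0\}$. Each $u_l$ is horizontal and has area zero. Lemma \ref{lem:orbits} remains valid, since $\xi$ has changed by $O(1/R)$ in $C^1$ on these balls.

The $N$-fold cover of $u_l\cap Y$ is an $N$-orbit $\gamma_l$. It is a nondegenerate minimum of a small Hamiltonian, so $\deg\gamma_l=0$. Also $k_i(\gamma_l)=0$ for $i\neq l$.

\medskip\noindent\emph{Step 2: a fibration over $\C$ and its deformation.}
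Let $g_0(w)=w^N-\alpha\beta(|w|)$. Here $\alpha>0$ is small, and $\beta$ is a cut-off function equal to $1$ on $[0,1/2]$ and to $0$ near $1$. On the unit disc, $g_0$ preserves orientation, has $N$ simple zeros near which it is holomorphic, and is invariant under rotation by $2\pi/N$. Consider smooth maps $g:\C\to\Delta$ of the form
\[
g(w)=c\,g_0(w)\quad\text{for }|w|\leq1,\qquad g(w)=r(|w|)\,(w/|w|)^N\quad\text{for }|w|\geq1 ,
\]
with $c>0$ and $r>0$. We fix $r$ on $[2,\infty)$ so that $r'>0$ on $[2,3)$ and so that $g$ maps $\{|w|\geq3\}$ to the circle $\rho=R$. The pull-back $g^*\X$ is a fibration with $N$ singular fibres and a cylindrical end modelled on the $N$-fold cover of $Y$.

We make the orbits on the end nondegenerate by a small Hamiltonian perturbation supported away from the $\gamma_l$. We turn it on over a compact part of $2<|w|<3$. The curvature there is strictly positive away from the $u_l$, so it remains nonnegative.

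For small $c$ we can take $r$ increasing. The whole fibration then has nonnegative curvature, and we call it the \emph{initial} fibration. We deform it in three stages, always keeping the end fixed.

First, increase $c$ to a value independent of $R$. This forces $r$ to decrease on one interval. By Lemma \ref{lem:orbits}(1), the negative curvature created is at most $N\int^\infty O(\rho^{-2})\,d\rho$, which is bounded independently of $R$.

Second, choose $n+1$ loops in the unit disc, based at $0$ and otherwise disjoint, each enclosing $k$ consecutive zeros of $g$. We take them to be rotated copies of one another. By $(H_k)$, over a neighbourhood of their union the fibration is a product with fibre $M$, and the form is $\omega+d\eta$ for some one-form $\eta$. Cut off $\eta$ by a function on the base, moving linearly. The form becomes $\omega$ over a smaller neighbourhood $\Sigma$, which is a sphere with $n+2$ holes. The data in this region do not depend on $R$.

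Third, make the complex structure on the fibres over $\Sigma$ constant, equal to $J|_M$, and stretch the boundary circles of $\Sigma$. This creates no curvature. In the limit we obtain $M\times S^2$, together with $n+1$ copies of $W$ and a fibration $W_0$ containing the end.

There is thus a constant $\Upsilon$, independent of $R$, which bounds the negative curvature throughout the deformation. In the limit it bounds the sum of the negative curvatures of the pieces. We now fix $R$ so large that Remark \ref{rem:apply} applies with energy bound $\Upsilon$.

\medskip\noindent\emph{Step 3: compactness.}
On the end, choose a translation-invariant complex structure on the fibres which is close to $J$, standard on tiny neighbourhoods of the $\gamma_l$, and otherwise generic. Nonconstant spheres and nontrivial Floer cylinders ending at $\gamma_l$ must leave these neighbourhoods. So we may assume that all such cylinders are regular. We may also assume that no simple sphere with $c_1\leq0$ meets $\gamma_l$, since the space of such spheres has dimension $2c_1-3<0$.

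We claim that, along the whole deformation, stable sections of area at most $0$ asymptotic to $\gamma_l$ do not break at the end. If they did, the levels in the cylinder would have total energy at most $\Upsilon$. Let $v$ be the main component of the last level. It runs from some $N$-orbit $\gamma$ to $\gamma_l$, and
\[
[v]\cdot E_i=k_i(\gamma)-k_i(\gamma_l).
\]
We have $a_l=0$, and all $a_i$ and $k_i(\gamma)$ are nonnegative. So \eqref{eq:discrepancy}, \eqref{eq:degree}, \eqref{eq:index} and Proposition \ref{prop:nef} give
\[
\ind v=-\deg\gamma-2P\cdot[v]-2\sum a_ik_i(\gamma)\leq0 .
\]
A nontrivial regular cylinder has index at least one, so $v$ is the trivial cylinder over $\gamma_l$. The last level must then contain a nonconstant sphere meeting $\gamma_l$. This sphere has $c_1\leq0$ by Remark \ref{rem:apply}, and so does the underlying simple sphere. This contradiction proves the claim. The same argument applies to the classes in $W_0$ that can contribute to a glued class of area at most $0$.

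These compact moduli spaces are ordinary spaces of stable maps. Indeed, near $\gamma_l$ the equation on the end is
\[
\partial_sz+\sqrt{-1}\,\partial_\theta z=2\epsilon z,\qquad 0<\epsilon\ll1,
\]
where now $w=e^{s+\sqrt{-1}\theta}$. A solution tends to $0$ exactly when $z'=e^{-2\epsilon s}wz$ extends holomorphically over $w=\infty$. Using the coordinates $(z',1/w)$, add a copy of $\C^n$ as the fibre over $\infty$. Our sections become the closed sections of the resulting open almost complex manifold. Hence (V1)--(V3) apply, and the numbers $n_\sigma$ with $\Omega(\sigma)\leq0$ are constant along the deformation.

\medskip\noindent\emph{Step 4: the initial count.}
In the initial fibration the curvature is nonnegative. So a stable section of area at most $0$ has no bubbles and is horizontal. If it is asymptotic to $\gamma_l$, it must be the pull-back of $u_l$.

This section has index $\deg\gamma_l=0$. An element of the kernel of its linearised operator is a decaying holomorphic section of the linear model, which has fibre $\C^n$ and form $\omega_{\C^n}+d(|z|^2g^*(r^2d\theta))$. Such a section has area zero by Stokes' theorem. The model has nonnegative curvature, so the section is horizontal and therefore vanishes. Thus $u_l$ is regular.

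Consequently $n_\sigma=\pm1$ for the class of $u_l$, and $n_\sigma=0$ for all other classes of area at most $0$ asymptotic to $\gamma_l$.

\medskip\noindent\emph{Step 5: the final count.}
Suppose that $\mu\neq0$ and $\sum\mu_l\lambda_l=0$. After rescaling $\mu$ and renumbering, all $\mu_l$ have nonnegative valuation and $\mu_1$ has valuation zero.

Consider classes $\sigma$ asymptotic to $\gamma_1$. If $\sigma$ has types $l_1,\dots,l_{n+1}$ over the $n+1$ groups of singular fibres, put $\mu(\sigma)=\mu_{l_1}\cdots\mu_{l_{n+1}}$. Otherwise put $\mu(\sigma)=0$. Let
\[
\Phi=\sum_{\Omega(\sigma)\leq0}\mu(\sigma)\,n_\sigma\,T^{\Omega(\sigma)} .
\]
By Step 4, $\Phi=\pm\mu_1^{n+1}$, which has nonzero constant term.

Now compute $\Phi$ from \eqref{eq:split}. Modulo positive powers of $T$, it is a sum of integrals over the classes $[\mathcal M_A]^{\mathrm{vir}}$. Each integrand has one factor coming from $W_0$ and $n+1$ factors which, up to powers of $T$, are pull-backs of $\sum\mu_lS_l$. By assumption this class has no component in degree zero, so all its components have degree at least two. The integrand thus has degree at least $2n+2$.

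But $\mathcal M_A$ is empty unless $c_1(A)\leq0$, and in that case its virtual dimension is at most $2n$. So every integral vanishes, and $\Phi$ has no constant term. This is a contradiction.

Finally, two elements of $\Lambda$ are always linearly dependent over $\Lambda$, so $e\leq1$.
\end{proof}

\begin{rem}\label{rem:modify}
Once $R$ is fixed, the proof uses the part of $(\X,\Omega_R)$ over a sufficiently small disc about $0$ only through two properties: its curvature is nonnegative, and it contains the sections $u_l$. We may therefore replace this part by any fibration with nonnegative curvature which agrees with it near the boundary and on the sets $B\times\Delta$. We then define type $l$ by the intersection numbers of $u_l$ with the components of all singular fibres. The conclusion holds for the fibration $W$ built from the modified family.
\end{rem}

\section{Proof of Theorem \ref{theorem:dummy}}\label{theorem:dummy}
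\vspace{-2.2em}\noindent\makebox[0pt][l]{}\par\vspace{1.2em}
We prove Theorem \ref{thm:deg} in this section. Let $\pi:\widehat\X\to\X$ be a log resolution of $(\X,X_0)$ obtained by blowing up an ideal cosupported in $X_0$. For small $\epsilon>0$, the class $\pi^*L+\epsilon\,\mathcal O(1)$ contains a K\"ahler form, and over $\Delta\setminus0$ it equals $L$. So $\widehat\X$ is a normal crossings degeneration, and it satisfies $(H_k)$ for some $k$.

The class $P=\pi^*K_\X$ is a limit of relatively ample classes, so it is nef in our sense. Equation \eqref{eq:discrepancy} holds with $a_i$ the log discrepancy of $E_i$ with respect to $(\X,X_0)$. These numbers are nonnegative because the pair is log canonical. The strict transform of each component of $X_0$ is essential.

\begin{proof}[Proof of (a)]
Suppose that there are two distinct divisors over $\X$ with log discrepancy zero. Their centres lie in $X_0$. Make a base change $t\mapsto t^d$, with $d$ divisible by the order of $f$ along both divisors. The result is again a minimal degeneration, and its monodromy $\varphi^d$ has finite order. The two divisors lift to divisors of multiplicity one and log discrepancy zero; see \cite[Proposition 5.20]{KM98} and its proof. A log resolution on which both appear has two essential components. This contradicts Proposition \ref{prop:nonvanishing}.

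Hence $X_0$ is irreducible and $(\X,X_0)$ is purely log terminal. By \cite[Proposition 5.51 and Theorem 5.50]{KM98}, $X_0$ is normal and klt.
\end{proof}

\begin{proof}[Proof of (b)]
Suppose that $\X$ is smooth and $X_0$ is singular. Choose $\pi$ to be an isomorphism away from the critical locus. By Remark \ref{rem:resolve}, every component of multiplicity one is essential. Proposition \ref{prop:nonvanishing} gives a section class of $W$ with $\langle\pt\rangle_\sigma\neq0$, and Proposition \ref{prop:vanishing} says that there is none.
\end{proof}

\begin{proof}[Proof of (c)]
Let $p$ be an isolated complete intersection singular point of $X_0$. We modify the family near $p$ so as to split off a singular fibre with smooth total space. By flatness, near $p$ we have
\[
\X=\{g(y,t)=0\}\subset\C^{n+c}\times\Delta,\qquad f=t,
\]
where $g$ takes values in $\C^c$ and $p$ is the origin. Choose the ideal defining $\pi$ to have cosupport $\operatorname{Sing}X_0$. Fix $R$ as in Proposition \ref{prop:nonvanishing}, applied to the strict transform of $X_0$. Let $U$ be a neighbourhood of $p$ small enough for Remark \ref{rem:modify}.

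On $U\setminus p$ we have $\Omega_R=dd^c\psi$. The function $\psi$ is strictly plurisubharmonic and tends to $-\infty$ at $p$, because up to a bounded term it is $\epsilon\log\sum|h_a|^2$, up to a positive factor, for generators $h_a$ of the ideal. Replace $\psi$ by a regularised maximum of $\psi$ and $|y|^2+|t|^2-C$, with $C$ large. The new K\"ahler form equals $\Omega_R$ near $\partial U$, and is the restriction of a Euclidean form near $p$.

In a smaller ball, replace $\{g=0\}$ by $\{g=\chi\eta\}$. Here $\chi$ is a cut-off function equal to $1$ near $p$, and $\eta\in\C^c$ is small and generic. Where $\chi$ varies, $t$ is a submersion and the change is $C^\infty$-small. So the fibres stay symplectic and the curvature stays positive.

By Sard's theorem, $\{g=\eta\}$ and its fibre over $t=0$ are smooth. Let $\Gamma$ be the locus where $\partial_yg$ has rank less than $c$. It contains $p$, and as a determinantal locus it has dimension at least $c$ there. It meets $\{g=0\}$ only at $p$. Hence $g|_\Gamma$ is finite and maps onto a neighbourhood of $0\in\C^c$. It follows that the modified family has a finite, nonempty set of new critical points, all with $t\neq0$.

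We check that $-c_1=\kappa[\Omega]$ near each new singular fibre. Let $Z$ be the modified family with the remaining exceptional divisors of $\pi$ removed, and let $U'\subset Z$ be the part inside the smaller ball. The class $c_1+\kappa[\Omega]$ vanishes on $Z\setminus U'$, because $K_\X\sim_\Q\kappa L$. The piece $U'$ is diffeomorphic to a Stein domain of complex dimension $n+1$. Since $2n>n+1$,
\[
H^2(U',\partial U';\R)\cong H_{2n}(U';\R)=0 .
\]
So the class vanishes on $Z$. In particular $-c_1$ is nef near each new singular fibre.

Resolve the new singular fibres, and build $W$ from the resulting family. By Remark \ref{rem:modify}, $\langle\pt\rangle_\sigma\neq0$ for some $\sigma$. By Remark \ref{rem:resolve}, Proposition \ref{prop:vanishing} applies at any new singular fibre. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:twist} and \ref{thm:example}}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
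Suppose that $\omega$ and $c_1$ are never both positive on $\pi_2(M)$. By linear algebra, either $\omega$ vanishes on $\pi_2(M)$, or $c_1=-\kappa\omega$ on $\pi_2(M)$ for some $\kappa\geq0$.

Let $\X'\to\Delta$ be the standard Lefschetz fibration with one singular fibre and vanishing cycles $V_1,\dots,V_b$; its construction in \cite[Section 1]{Sei03} is local near the spheres. After adding an area form from the base, it is a degeneration with monodromy $\tau_{V_1}\cdots\tau_{V_b}$.

Up to homotopy, $\X'$ is obtained from $M$ by attaching cells of dimension $n+1\geq3$. So $\pi_2(M)\to\pi_2(\X')$ is onto, and $H^2(\X')\to H^2(M)$ is injective. It follows that $-c_1(\X')$ is nef. If $\omega$ vanishes on $\pi_2(M)$, take $\Theta$ to be any representative of $-c_1(\X')$ plus a large multiple of $\Omega$. Otherwise take $\Theta=\kappa\Omega$.

Blow up the nodes. This gives a nef normal crossings degeneration. Each exceptional divisor has multiplicity two and log discrepancy $n-1\geq0$. The only other component is the strict transform of the singular fibre, which is essential.

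If the monodromy had finite order, Proposition \ref{prop:nonvanishing} would give a section class of $W$ with $\langle\pt\rangle_\sigma\neq0$. This contradicts Proposition \ref{prop:vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We use the classical fact that $\mathrm{Gr}(2,5)\subset\mathbb P^9$ has a small dual variety. A hyperplane is a skew form on $\C^5$, and it is tangent to the Grassmannian exactly when its rank is two. Such forms have codimension three. So there are linear forms $\ell_1,\ell_2$ spanning a pencil with no tangent member. Equivalently, $(\ell_1,\ell_2)$ is a submersion on the affine cone over $\mathrm{Gr}(2,5)$ away from its vertex.

Let $\mathcal C\subset\mathbb P^{10}$ be the projective cone, with vertex $o$ and extra coordinate $w$. It is Gorenstein of dimension $7$, with $K_{\mathcal C}=\mathcal O(-6)$. Take general quartics
\[
F_j=w^3\ell_j+(\text{terms of degree at most $2$ in }w),\qquad j=1,2,
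\]
and put
\[
X_{s,t}=\mathcal C\cap\{F_1=sw^4,\ F_2=tw^4\}.
\]
These are fivefolds with ample canonical bundle $\mathcal O(2)$.

By Bertini's theorem, $X_{0,0}$ is smooth away from $o$. Near $o$ the terms of higher order have small differential. Since the tangent spaces of the cone are invariant under scaling, $(F_1,F_2)/w^4$ is a submersion on a punctured neighbourhood of $o$ in $\mathcal C$. Hence $X_{s,t}$ is smooth for all small $(s,t)\neq(0,0)$.

The variety $X_{0,0}$ is normal, Gorenstein and singular at $o$. Its tangent cone there is the cone over the smooth fourfold $\mathrm{Gr}(2,5)\cap\{\ell_1=\ell_2=0\}$, whose canonical bundle is $\mathcal O(-3)$. Blowing up $o$ resolves the singularity, with discrepancy $2$. By inversion of adjunction \cite[Theorem 5.50]{KM98}, the family $\{X_{0,t}\}$ is a minimal degeneration with ample canonical class.

A punctured ball in $\C^2$ is simply connected. So the loop $\{s=0,\ |t|=\epsilon\}$ contracts through smooth members of a family which carries a closed fibrewise K\"ahler form in the canonical class. Its monodromy is therefore Hamiltonian.

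For $n>5$, take the product with $n-5$ copies of a fixed curve of genus two.
\end{proof}

\begin{thebibliography}{LMP99}
\small
\bibitem[BH26]{BH26} S. Bai and S. Haney, \emph{On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720.
\bibitem[Du26]{Du26} Y. Du, \emph{Family Seiberg--Witten invariant and symplectic mapping class group on 4-manifolds with concave boundaries}, arXiv:2612.06671.
\bibitem[EF26]{EF26} D. Eriksson and G. Freixas i Montplet, \emph{Spectrum of singularities, analytic torsion and Calabi--Yau degenerations}, arXiv:2609.12849.
\bibitem[FHS95]{FHS95} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).
\bibitem[FO99]{FO99} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).
\bibitem[FP24]{FP24} J. Fern\'andez de Bobadilla and T. Pe{\l}ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).
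\bibitem[Fri83]{Fri83} R. Friedman, \emph{A degenerating family of quintic surfaces with trivial monodromy}, Duke Math. J. 50 (1983).
\bibitem[GG19]{GG19} V. Ginzburg and B. G\"urel, \emph{Conley conjecture revisited}, Int. Math. Res. Not. (2019).
\bibitem[IP04]{IP04} E. Ionel and T. Parker, \emph{The symplectic sum formula for Gromov--Witten invariants}, Ann. of Math. 159 (2004).
\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[Kob84]{Kob84} R. Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).
\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem[KRW23]{KRW23} A. Keating and O. Randal-Williams, \emph{On the order of Dehn twists}, New York J. Math. 29 (2023).
\bibitem[LMP99]{LMP99} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. 135 (1999).
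\bibitem[LN24]{LN24} L. Lunardon and J. Nicaise, \emph{Birational invariance of motivic zeta functions of $K$-trivial varieties, and obstructions to smooth fillings}, arXiv:2401.17772.
\bibitem[LR01]{LR01} A.-M. Li and Y. Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).
\bibitem[LT98]{LT98} J. Li and G. Tian, \emph{Virtual moduli cycles and Gromov--Witten invariants of general symplectic manifolds}, in Topics in symplectic 4-manifolds, Int. Press, 1998.
\bibitem[McD00]{McD00} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).
\bibitem[McD09]{McD09} D. McDuff, \emph{Hamiltonian $S^1$-manifolds are uniruled}, Duke Math. J. 146 (2009).
\bibitem[McL19]{McL19} M. McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. 23 (2019).
\bibitem[Mil65]{Mil65} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton Univ. Press, 1965.
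\bibitem[Mor83]{Mor83} J. Morgan, \emph{Topological triviality of various analytic families}, Duke Math. J. 50 (1983).
\bibitem[MS12]{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem[Par16]{Par16} J. Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).
\bibitem[Ped22]{Ped22} R. Pedrotti, \emph{Fixed point Floer cohomology of disjoint Dehn twists on a $w^+$-monotone manifold with rational symplectic form}, arXiv:2203.05979.
\bibitem[Sei97]{Sei97} P. Seidel, \emph{Floer homology and the symplectic isotopy problem}, D.Phil. thesis, Oxford, 1997.
\bibitem[Sei00]{Sei00} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).
\bibitem[Sei03]{Sei03} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).
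\bibitem[Sei08]{Sei08} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, Lecture Notes in Math. 1938, Springer, 2008.
\bibitem[Ton15]{Ton15} D. Tonkonog, \emph{Commuting symplectomorphisms and Dehn twists in divisors}, Geom. Topol. 19 (2015).
\bibitem[Voi90]{Voi90} C. Voisin, \emph{D\'eg\'en\'erations de Lefschetz et variations de structures de Hodge}, J. Differential Geom. 31 (1990).
\bibitem[YZ26]{YZ26} Q. You and Z. Zhang, \emph{Exotic diffeomorphisms and the filling-in problem for complex surfaces}, arXiv:2611.37543.
\end{thebibliography}
\end{document}
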